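\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fb}{\bar F}
\newcommand{\s}{\sigma}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\cd}{cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[The Rost invariant for $E_8$]{The Rost invariant for $E_8$ and descent along solvable extensions}
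\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an $E_8$-torsor which is split by a solvable extension is trivial as soon as it has a zero-cycle of degree one. It follows that the Rost invariant for $E_8$ has trivial kernel over the function field of any surface over a finite or $p$-adic field, and that Serre's question on zero-cycles on $E_8$-torsors is equivalent to Tits's question on splitting them by radicals. The main step applies to every absolutely almost simple group: a Galois extension whose degree avoids Serre's set of primes $S(G)$ does not change the Tits index.
\end{abstract}

\maketitle
\tableofcontents

Write $E_8$ for the split group of that type over a field $F$. It is its own automorphism group, so a class $\xi\in H^1(F,E_8)$ is the same thing as an $F$-group of type $E_8$. One would like to read off from invariants whether $\xi$ is trivial. For all other quasi-split simply connected exceptional groups, the Rost invariant $R$, with values in $H^3(F,\Q/\Z(2))$, does this. That is Garibaldi's theorem \cite{Ga01}; see also \cite{Ch03}. For $E_8$ the kernel of $R$ can be nontrivial, and in characteristic zero Semenov \cite{Sem} constructed a further invariant $u(\xi)\in H^5(F,\Z/2)$ on it.

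Say that $\xi$ has \emph{index one} if it is split by finite separable extensions whose degrees have greatest common divisor $1$, i.e., if the torsor has a zero-cycle of degree one. In characteristic zero,
\begin{equation}\tag{$*$}\label{crit}
\xi \text{ has index one}\iff R(\xi)=0 \text{ and } u(\xi)=0 .
\end{equation}
This combines \cite{Sem} at the prime $2$, Chernousov's theorems \cite{Ch10}, \cite{Ch94} at $3$ and $5$, and \cite{Ti92} at the other primes. What has been missing is a way back down to $F$. Serre asked whether a torsor of index one is trivial \cite[\S2.4]{Se95}. For the other quasi-split simply connected or adjoint exceptional groups the answer is yes, because of Garibaldi's theorem \cite{Bl}. For $E_8$ it has been known only over special fields, for instance iterated Laurent series fields \cite{ORS}. We prove it for every torsor that can be split by radicals.

\begin{mainthm}\label{MT}
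Let $F$ be any field, and suppose that $\xi\in H^1(F,E_8)$ is split by a Galois extension with solvable group. If $\xi$ has index one, then $\xi$ is trivial. In particular, in characteristic zero $\xi$ is trivial if and only if $R(\xi)=0$ and $u(\xi)=0$.
\end{mainthm}

Over many fields of arithmetic interest the solvability hypothesis holds automatically, by the theorem of de Jong, He and Starr \cite{dJHS}.

\begin{cor}\label{surf}
Let $F$ have transcendence degree at most $2$ over a perfect field $k$ whose absolute Galois group is prosolvable.
\begin{enumerate}
\item Every $\xi\in H^1(F,E_8)$ of index one is trivial.
\item If $k$ is finite or $p$-adic, then the Rost invariant on $H^1(F,E_8)$ has trivial kernel.
\item If $F$ is the function field of a surface over a finite field, then a class in $H^1(F,E_8)$ that is trivial over the completion of $F$ at every discrete valuation is trivial.
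\end{enumerate}
\end{cor}

Over the fields in (2), then, $E_8$ is no longer an exception to Garibaldi's theorem. No characteristic or residue characteristic is excluded. For function fields of $p$-adic \emph{curves} with $p>5$, statement (2) is due to Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS}.

\begin{para}
Tits showed that torsors under simple groups of all other types are split by radicals, and asked whether this holds for $E_8$ too; see \cite[\S1]{Re}. Reichstein has related this problem to Serre's question \cite{Re}. The two turn out to be the same.
\end{para}

\begin{cor}\label{equiv}
The following statements, each taken over all fields of characteristic zero, are equivalent.
\begin{enumerate}
\item Every $E_8$-torsor is split by a solvable extension.
\item Every $E_8$-torsor of index one is trivial.
\item Every $E_8$-torsor on which $R$ and $u$ vanish is trivial.
\end{enumerate}
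\end{cor}

\begin{para}
If $F$ has characteristic zero and cohomological dimension at most $2$, both invariants vanish. So Serre's Conjecture II holds for every $E_8$-torsor that is split by radicals. Gille \cite{Gi01} proved this for cyclic extensions of degree $2$, $3$ and $5$, building on work of Harder \cite{Ha} and Chernousov \cite{Ch89}.
\end{para}

Those arguments find a subgroup by examining a few conjugate parabolic subgroups, and they depend on the degree being small. The heart of this paper is a different method, which treats all the remaining primes at once and has nothing to do with $E_8$. Following \cite[\S2.2]{Se95}, let $S(G)$ be the set of primes dividing $2(n+1)$ in type $A_n$; let it be $\{2,3\}$ in types $D_4$, $F_4$, $E_6$, $E_7$; $\{2,3,5\}$ in type $E_8$; and $\{2\}$ in the other types.

\begin{thm}\label{index}
Let $G$ be an absolutely almost simple group over any field $F$, and let $L/F$ be a finite Galois extension whose degree is divisible by no prime in $S(G)$. Then $G$ and $G_L$ have the same Tits index. In particular, if $G$ is anisotropic then so is $G_L$, and an $E_8$-torsor split by a Galois extension of degree prime to $30$ is trivial.
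\end{thm}

To our knowledge the last assertion is new already for cyclic extensions of degree $7$.

Section \ref{normsec} proves Theorem \ref{index}. Section \ref{polysec} produces a convenient maximal torus when the degree is $2$, $3$ or $5$, and Sections \ref{twosec}--\ref{threesec} treat these three degrees. Section \ref{endsec} assembles the pieces.

\begin{rmk}[What is not proved]
We do not answer Tits's question, and so we do not prove Conjecture II for $E_8$ in general. Our method needs a cyclic Galois group at each step. We also claim only that certain kernels are trivial, not that the maps are injective.
\end{rmk}

\subsection*{Notations and conventions}
Fields have characteristic zero, except in \ref{lift} and Section \ref{endsec}. We write ${}_\eta G$ for the twist of $G$ by $\eta$, and $\pf{a_1,\dots,a_n}$ for $\bigotimes\qf{1,-a_i}$. Tits indices are as in the tables of \cite{Ti66}. A subgroup is \emph{standard} if over $\Fb$ it is the derived group of a Levi subgroup. In a simply laced, simply connected group, such a subgroup is simply connected and each of its simple factors has Rost multiplier $1$.

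A simply connected group $G$ with trivial Tits class is ${}_\xi G_0$ with $G_0$ quasi-split and $\xi\in H^1(F,G_0)$. We put $r(G)=R(\xi)$. Three facts are used throughout.
\begin{itemize}
\item[(R1)] $r({}_\eta G)=r(G)+R(\eta)$ for $\eta\in H^1(F,G)$ \cite{Gi00}.
\item[(R2)] $R$ has trivial kernel for quasi-split groups of type $D_4$ and for split groups of type $D_5$, $D_7$, $E_6$, $E_7$ \cite{Ga01}, \cite{Ch03}.
\item[(R3)] If $B$ is central simple of prime degree, then on $H^1(F,SL_1(B))=F^*/\Nrd(B^*)$ the invariant $R$ is a unit multiple of $\nu\mapsto[B]\cup(\nu)$, and it has trivial kernel \cite[12.2]{MS}.
\end{itemize}

\section{Norms and regular elements}\label{normsec}

In this section $G$ is absolutely almost simple and simply connected, with adjoint group $\bar G$, and $K/F$ is cyclic of prime degree $\ell$ with generator $\s$. For $g\in G(K)$ put
\[
N(g)=g\,\s(g)\cdots\s^{\ell-1}(g).
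\]
Since $\s(N(g))=g^{-1}N(g)g$, the conjugacy class of $N(g)$ is defined over $F$. This is the norm map from the theory of base change \cite{Ko}. We will move $g$ along an affine line and show that this class acquires an $F$-point.

\begin{para}[Realizations]\label{gerbe}
Let $\chi\colon G\to C$ be the quotient of $G$ by conjugation. By Steinberg \cite{St}, the set $G^{\rm reg}$ of regular elements is open and its complement has codimension $3$. The map $\chi\colon G^{\rm reg}\to C$ is smooth and surjective, each of its geometric fibres is one conjugacy class, and it has a section if $G$ is split. Centralizers of regular elements are commutative \cite[III.1]{SS}.

Given a morphism $c\colon Y\to C$, a \emph{realization} of $c$ is a pair $(P,x)$, where $P$ is a $\bar G$-torsor over $Y$ and $x$ is an everywhere regular section of the twisted group ${}_PG$ with $\chi(x)=c$. The action map $\bar G\times G^{\rm reg}\to G^{\rm reg}\times_CG^{\rm reg}$ is smooth and surjective. So realizations exist \'etale locally, any two are locally isomorphic, and the stabilizers in $\bar G$ descend to a smooth commutative group scheme $J$ over $C$. In other words, realizations form a gerbe banded by $J$. (This is the group version of a construction familiar from Higgs bundles \cite{DG}.)

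By \cite[IV.3]{Gir}, there is therefore a class $[c]\in H^2(Y,J)$ that vanishes exactly when $c$ has a realization. In that case $H^1(Y,J)$ acts simply transitively on the isomorphism classes of realizations. All of this is compatible with base change in $Y$.
\end{para}

\begin{lem}\label{exponent}
Suppose that $\ell\notin S(G)$, and that $\ell\ne3$ in type $G_2$. For every maximal torus $T$ of $\bar G$, the group $H^1(F,T)$ is killed by an integer prime to $\ell$.
\end{lem}

\begin{proof}
On cocharacters, the map $\lambda\mapsto\sum_\alpha\qf{\alpha,\lambda}\alpha^\vee$, summed over all roots, is a scalar. Its trace shows that the scalar is $2h$, where $h$ is the Coxeter number. The map factors through a permutation module, so $2h$ kills $H^1(F,T)$ by Hilbert's Theorem 90. This settles types $A_n$ and $D_4$ and the exceptional types. In the remaining types use the Galois-stable set $\{\pm e_i\}$ of the usual coordinates and the map $\lambda\mapsto\sum_{e}\qf{2e,\lambda}e=4\lambda$.
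\end{proof}

\begin{prop}\label{key}
Let $\ell$ be as in Lemma \ref{exponent}, let $g\in G(K[t])$, and put $n=N(g)$. Suppose that $n(t)$ is regular for every $t\in\Fb$, that $g(0)\in G(F)$, and that $n(0)$ is semisimple. Then $n(1)$ is conjugate over $\Fb$ to an element of $G(F)$.
\end{prop}

\begin{proof}
The point $c=\chi(n)$ is fixed by $\s$, so it is a morphism $\A^1_F\to C$. Over $K$ it has the realization $x$ given by $n$ and the trivial torsor. Let $F'$ be the smallest extension over which $G$ has inner type; its degree is prime to $\ell$. Over $F'$ the split group is a twist of $G$ by a $\bar G$-torsor, so Steinberg's section realizes $c$ there. By restriction and corestriction $[c]=0$. Hence $c$ has a realization $y$ over $\A^1_F$.

Write $x=y_K+z$ with $z\in H^1(\A^1_K,J)$. The fibre $T$ of $J$ at $c(0)$ is a maximal torus of $\bar G$. By Lemma \ref{exponent} there is an integer $a$ such that $a\ell$ acts as the identity on $H^1(F,T)$. Consider the realization
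\[
y'=y+a\cdot\cores_{K/F}(z)
\]
over $\A^1_F$. At $t=0$, the realization $x$ comes from the realization $x_0$ over $F$ given by $g(0)^\ell$ and the trivial torsor. Write $x_0=y(0)+z_0$ with $z_0\in H^1(F,T)$. Then $z(0)$ is the restriction of $z_0$, and so
\[
y'(0)=y(0)+a\ell z_0=x_0 .
\]
Thus the $\bar G$-torsor underlying $y'$ is trivial at $t=0$. In characteristic zero, every torsor on the affine line under a connected reductive $F$-group is constant \cite{RR}. So this torsor is trivial, and $y'(1)$ is a regular element of $G(F)$ lying over $\chi(n(1))$.
\end{proof}

Suppose now that $G_K$ is isotropic. Fix a minimal $K$-parabolic subgroup $P$ with Levi subgroup $M$, and let $U$, $U^-$ be the unipotent radicals of $P$ and its opposite. Let $G(K)^+$ be the group generated by $U(K)$ and $U^-(K)$. It is normal in $G(K)$, and $G(K)=G(K)^+M(K)$ \cite[\S6]{BT}. A long enough product of copies of $U$ and $U^-$ dominates $G_K$. Restricting scalars, we obtain a dominant $F$-morphism
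\[
\pi\colon\A^m\to R_{K/F}G\quad\text{with}\quad\pi(0)=1,\quad\pi(F^m)\subset G(K)^+ .
\]
In particular $G(K)^+$ is dense in $R_{K/F}G$. Projecting from the big cell $U^-MU$ shows that $M(K)\cap G(K)^+$ is dense in $R_{K/F}M$.

\begin{lem}\label{path}
If $g_0,g_1\in G(K)$ have regular norms and $g_1g_0^{-1}\in G(K)^+$, then there is a $g\in G(K[t])$ with $g(0)=g_0$ and $g(1)=g_1$ whose norm is regular for every $t\in\Fb$.
\end{lem}

\begin{proof}
Over $\Fb$ the norm is the multiplication map $G^\ell\to G$, so the locus $Z\subset R_{K/F}G$ where the norm is irregular has codimension $3$. Replace $\pi$ by $(y,y')\mapsto\pi(y)\pi(y')$. This map is smooth wherever either factor is, so now $\pi$ is smooth outside a set of codimension at least $2$. Hence the preimage under $\pi$ of any translate of $Z$ has codimension at least $2$.

Choose $b\in G(K[t])$ with $b(0)=1$ and $b(1)=g_1g_0^{-1}$, and set $g(t)=\pi\bigl(t(t-1)y\bigr)\,b(t)\,g_0$. For each $t\neq0,1$, the $y$ with $g(t)\in Z$ form a set of codimension at least $2$. The union of these sets is not dense, and any $y\in F^m$ outside it will do.
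\end{proof}

\begin{proof}[Proof of Theorem \ref{index} in characteristic zero]
We may take $G$ simply connected. Type $G_2$ is covered by Springer's theorem on quadratic forms, so we exclude it. As $[L:F]$ is odd, the Galois group is solvable \cite{FT}. So we may assume that $L=K$ is cyclic of prime degree $\ell\notin S(G)$, and that $G_K$ is isotropic. The Galois action on the Dynkin diagram has the same image over $F$ and over $K$. It therefore suffices to find an $F$-parabolic subgroup of the same type as $P$.

Let $\lambda$ be the sum of the coroots of the roots in $U$. This $K$-cocharacter depends only on $(P,M)$; it has centralizer $M$ and defines $P$. Choose $g_0\in G(F)$ with $g_0^\ell$ regular semisimple. The group $G(K)^+$ is transitive on pairs consisting of a minimal parabolic subgroup and a Levi subgroup of it. So there is a $g_1\in G(K)^+g_0$ with
\[
g_1\,\s(\lambda)\,g_1^{-1}=\lambda .
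\]
This equation implies $N(g_1)\in M(K)$, and it persists if we replace $g_1$ by $mg_1$ with $m\in M(K)$. Over $\Fb$ the map $m\mapsto N(mg_1)$ takes $R_{K/F}M$ onto $M$. Since $M(K)\cap G(K)^+$ is dense, we may assume that $n_1=N(g_1)$ is regular semisimple. Its centralizer $T_1$ is a maximal torus containing the image of $\lambda$.

By Lemma \ref{path} and Proposition \ref{key}, there is an $h\in G(\Fb)$ with $hn_1h^{-1}\in G(F)$. Let $\tau$ be an automorphism of $\Fb/F$ extending $\s$. From $\tau(n_1)=g_1^{-1}n_1g_1$ we get $h^{-1}\tau(h)g_1^{-1}\in T_1$, and therefore
\[
\tau(h\lambda h^{-1})=\tau(h)g_1^{-1}\,\lambda\,g_1\tau(h)^{-1}=h\lambda h^{-1}.
\]
Such $\tau$ generate the absolute Galois group of $F$. So $h\lambda h^{-1}$ is defined over $F$, and so is $hPh^{-1}$.
\end{proof}

\begin{para}[Prime characteristic]\label{lift}
If $F$ has prime characteristic, take a complete discrete valuation ring with residue field $F$ and fraction field $\tilde F$ of characteristic zero. Then $G$ lifts to a semisimple group scheme, with generic fibre $\tilde G$, and a finite separable extension $L/F$ lifts to an unramified extension $\tilde L/\tilde F$. The schemes of parabolic subgroups are smooth and projective, so $G_L$ and $\tilde G_{\tilde L}$ have the same index. This proves Theorem \ref{index} in general.
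\end{para}

\section{Polygons in the building}\label{polysec}

Our aim in Sections \ref{polysec}--\ref{threesec} is to prove that certain groups of type $E_8$ are isotropic. By the results of \cite{Ga01}, that is enough.

\begin{lem}\label{iso}
Let $G$ be an isotropic group of type $E_8$. Then $12\,r(G)=0$, and $G$ is split if $r(G)=0$.
\end{lem}

\begin{proof}
The class of $G$ comes from a maximal parabolic subgroup of $E_8$. By Hilbert's Theorem 90, it comes from the derived group of a Levi subgroup. That group is a product of groups $SL_n$ and at most one split group of type $D_5$, $D_7$, $E_6$ or $E_7$. The Rost invariants of these groups have order dividing $12$ \cite{GMS}, and (R2) applies.
\end{proof}

The next statement is a uniform version of reductions due to Harder \cite{Ha} and Chernousov \cite{Ch89}. Our proof borrows the length reduction of Deligne and Lusztig \cite{DL}.

\begin{prop}\label{torus}
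Let $G$ be an anisotropic group of type $E_8$, split by a cyclic extension $K/F$ of degree $\ell\in\{2,3,5\}$. Suppose that $F$ has no cyclic extension of prime degree less than $\ell$. Then $G$ has a maximal $F$-torus that is split by $K$.
\end{prop}

\begin{proof}
A generator $\s$ of the Galois group acts on the spherical building of $G_K$, which is a CAT(1) space. It preserves types and has no fixed point.

\emph{Step 1: $\s$ moves every point by at least $2\pi/\ell$.} Otherwise some orbit lies on a closed curve of length less than $2\pi$. Such a curve lies in a ball of radius less than $\pi/2$, so the orbit has a unique circumcentre \cite[II.2.7]{BH}, which is fixed.

\emph{Step 2: shortest displacements.} Call an element of the Weyl group a \emph{displacement} if it is the relative position of $D$ and $\s D$ for some chamber $D$. Let $w$ be a displacement of least length $|w|$. If $s$ is a simple reflection with $|sws|\le|w|$, then $sws$ is a displacement too. Indeed, we may assume $sws\ne w$ and, by symmetry, $|sw|<|w|$. Let $D'$ be the chamber $s$-adjacent to $D$ in position $sw$ to $\s D$. The position of $D'$ and $\s D'$ is $sw$ or $sws$, and minimality excludes the first.

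Such moves are called cyclic shifts. We use three facts about them. They lead to an element of least length in the conjugacy class \cite[3.2.9]{GP}. If $w$ has no eigenvalue $1$, they connect all elements of least length in the class \cite[3.2.7]{GP}. Finally, let $\vartheta\ge0$ be least such that $e^{i\vartheta}$ is an eigenvalue of $w$, and let $V_\vartheta=\ker(w+w^{-1}-2\cos\vartheta)$. After cyclic shifts, the closed fundamental chamber contains a unit vector of $V_\vartheta$ that lies only on those root hyperplanes which contain $V_\vartheta$ \cite[\S1]{HN}.

The corresponding point $p$ of $D$ is moved by exactly $\vartheta$. By Step 1, the characteristic polynomial of $w$ is a product of cyclotomic polynomials $\Phi_m$ with $2\le m\le\ell$. By the list of conjugacy classes \cite[App.~B]{GP}, it is one of
\[
\Phi_2^8,\qquad \Phi_3^4,\qquad \Phi_4^4,\qquad \Phi_2^4\Phi_4^2\ \ (\text{the class }2A_3+2A_1),\qquad \Phi_5^2 .
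\]
Moreover, every element of least length in the class of $w$ is a displacement.

\emph{Step 3: the polynomial is a power of $\Phi_\ell$.} Suppose not. Then it is $\Phi_2^8$ with $\ell\ge3$, or one of the next three with $\ell=5$. We first choose $w$ to stabilize a standard parabolic subsystem $\Psi$, of type $A_1$, $A_2$, $A_1\times A_1$ and $A_1$ respectively.

Each $w$-orbit of roots has sum zero, so it contains a positive root with negative image. Hence $w$ has least length in its class if each orbit contains only one such root. In the first three cases this holds for every positive system, and we may take $\Psi$ to be spanned by one orbit. In the fourth case, define the positive system by a small perturbation of a generic vector in $\ker(w^2+1)$. Again each orbit contains one such root. The roots negated by $w$ form a nonempty standard parabolic subsystem, and we take $\Psi$ spanned by one of its simple roots.

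Let $P$ be the parabolic subgroup of type $\Psi$ attached to $D$. Then $P$ and $\s P$ have a common Levi subgroup $M$. Identifying both reductive quotients with $M$, we get from $\s$ a semilinear automorphism $\phi$ of $M$. Suppose that $\phi$ fixes a Borel subgroup of $M$. The corresponding Borel subgroup of $P$ then gives a displacement of length $|w|-j$, where $j$ counts the positive roots of $\Psi$ that $w$ makes negative. We have $j>0$, since otherwise $w$ would fix the sum of the positive roots of $\Psi$. This contradicts minimality.

It remains to find the fixed Borel subgroup. In type $A_2$, the map $\phi$ acts trivially on the diagram, since $w$ has order $3$. In type $A_1\times A_1$ it swaps the factors, and we need only treat $\phi^2$ on one factor. So it suffices to show that a bijective $\s$-semilinear map $\phi$ of $K^m$ with $m\le3$ and $m<\ell$ fixes a complete flag. The characteristic polynomial of $\phi^\ell$ lies in $F[x]$, and by the hypothesis on $F$ it has a root $a\in F$. The eigenspace is a module over the cyclic algebra $(K/F,\s,a)$, of $K$-dimension less than $\ell$. So that algebra is split and there is a $\phi$-stable line. Now induct on $m$.

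\emph{Step 4: the torus.} If $\ell=2$, then $D$ and $\s D$ are opposite, and the apartment they span is $\s$-stable. Let $\ell$ be odd. By Step 3, $\vartheta=2\pi/\ell$ and no root is orthogonal to $V_\vartheta$. So $p$ is interior to $D$. Consider the geodesic polygon with vertices $\s^ip$, which has length $2\pi$. Step 1, applied to the midpoints of its edges, shows that it is a local geodesic. So it consists of two geodesics of length $\pi$ from $p$ to a point $p'$. Both start inside $D$, so both lie in the unique apartment containing $p$ and $p'$. This is the only apartment containing the polygon, so it is $\s$-stable. The corresponding $K$-split torus is defined over $F$.
\end{proof}

\section{${}^2\!A_8\subset E_8$}\label{twosec}

\begin{prop}\label{two}
A group $G$ of type $E_8$ that has index one and is split by a quadratic extension $K=F(\sqrt d)$ is isotropic.
\end{prop}

\begin{proof}
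The Chevalley involution $\omega\in E_8(\Q)$ inverts the split torus $T_0$ and acts on the subgroup $SL_9/\mu_3$ by inverse transpose. Twisting through $SL_9\rtimes\qf{\omega}\to E_8$ attaches a group $G(K,h)$ to each quadratic \'etale algebra $K$ and each hermitian form $h$ over $K$ of rank $9$ and determinant $1$. There is a map $SU(h)\to G(K,h)$ with Rost multiplier $1$.

Suppose that $G$ is anisotropic. By Proposition \ref{torus} it is given by a cocycle $\s\mapsto t\omega$ with $t\in T_0(F)$. This cocycle is cohomologous to $t^3\omega$, and $t^3$ lifts to $SL_9(F)$. So $G=G(K,h)$ for some $h$.

Let $h_0$ be the sum of $\qf1$ and four hyperbolic planes. We claim that $G(K,h_0)$ is split. It contains a split torus of rank $4$ coming from $SU(h_0)$. Among the roots $\varepsilon_i-\varepsilon_j$ and $\pm(\varepsilon_i+\varepsilon_j+\varepsilon_k)$ of $E_8$, only the eight roots $\pm(\varepsilon_i+\varepsilon_5+\varepsilon_{10-i})$ vanish on this torus. But a nonsplit group of type $E_8$ and relative rank at least $4$ has anisotropic kernel $D_4$. This proves the claim.

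Write $q_h$ for the trace form of $h$. By \cite[31.44]{KMRT}, $r(G)=e_3(q_h-q_{h_0})$. This vanishes, so the $20$-dimensional trace form of $h\perp\qf{-1}$ lies in $I^4F$. By Hoffmann's theorem \cite{Ho} it is isotropic. Hence $h=\qf1\perp h'$, where $q_{h'}$ is a $16$-dimensional form in $I^4F$. So $q_{h'}$ is similar to a Pfister form, which is split by $K$ and can be written $\pf{a,b,c,d}$. Thus
\[
h\cong\qf1\perp\qf{-e}\pf{a,b,c}\qquad\text{for some }a,b,c,e\in F^*.
\]

We compute $u$ for groups of this shape; compare \cite{GS}. All of them have trivial Rost invariant, so $u$ is a degree $5$ invariant of the square classes $a,b,c,d,e$, defined over $\Q$. If any one of these classes is trivial, the group is isotropic, hence split by Lemma \ref{iso}. By \cite[Part I, 16.4]{GMS}, the invariant is therefore either zero or $(a)(b)(c)(d)(e)$. Over $\R$, with all five classes equal to $-1$, the group contains a compact group of type $A_8$. It is not split, since the maximal compact subgroup of the split form has type $D_8$. So $u\ne0$ there by \eqref{crit}, and $u=(a)(b)(c)(d)(e)$.

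Since $G$ has index one, this symbol vanishes and $\pf{a,b,c,d,e}$ is hyperbolic. Its $18$-dimensional subform $q_h$ is then isotropic. So $SU(h)$ and $G$ are isotropic, a contradiction.
\end{proof}

\section{$A_4\subset E_8$}\label{fivesec}

Let $K/F$ be cyclic of degree $\ell\in\{3,5\}$ with generator $\s$. Let $G$ be simply connected of type $E_8$ or $D_4$, with an anisotropic maximal torus $T$ split by $K$. Then $1+\s+\dots+\s^{\ell-1}$ kills the root lattice. Taking inner products shows that the orbit of a root $\alpha$ spans a subsystem of type $A_{\ell-1}$. It defines a standard $F$-subgroup $A_\alpha=SL_1(B_\alpha)$, where $B_\alpha$ has degree $\ell$ and is split by $K$.

\begin{lem}\label{move}
Let $\alpha$ be a root and let $B$ be a central simple algebra of degree $\ell$ split by $K$. There are a root $\beta$ and a class $\eta\in H^1(F,T\cap A_\beta)$ such that ${}_\eta A_\alpha\cong SL_1(B)$.
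\end{lem}

\begin{proof}
The torus $T$ acts on $A_\alpha$ through $\bar T=R_{K/F}\Gm/\Gm$. Twisting by a class in $H^1(F,\bar T)=\Br(K/F)$ adds that class to $[B_\alpha]$. The cocharacter lattice $Y$ of $\bar T$ is an invertible $\Z[\zeta_\ell]$-module, and $(1-\s)Y$ lies in the coroot lattice of $A_\alpha$.

Extend a base for the roots of $A_\alpha$ to a base for $G$, and let $\beta$ be a simple root outside the smaller base and adjacent to it. The image of $\beta^\vee$ in $Y$ is the negative of a fundamental coweight, so it is not in $(1-\s)Y$. Thus $T\cap A_\beta\to\bar T$ is an isogeny of degree prime to $\ell$. Both tori have $H^1$ killed by $\ell$, so the isogeny is bijective on $H^1$.
\end{proof}

\begin{prop}\label{five}
Suppose that $F$ has no cyclic extension of degree $2$ or $3$. A group $G$ of type $E_8$ with $r(G)=0$ that is split by a cyclic extension of degree $5$ is isotropic.
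\end{prop}

\begin{proof}
If not, Proposition \ref{torus} provides a torus $T$ as above. Apply Lemma \ref{move} with $B$ split. We get $\eta\in H^1(F,A_\beta)$ with ${}_\eta G$ isotropic. Now $R(\eta)=r({}_\eta G)$ is killed by $5$, and also by $12$ by Lemma \ref{iso}. So $\eta$ is trivial by (R3), and $G\cong{}_\eta G$ is isotropic.
\end{proof}

\section{${}^3\!D_4\subset E_8$}\label{threesec}

Fix a cyclic cubic extension $K/F$. This case is harder because $r(G)$ is now a sum of two symbols, so (R3) does not apply directly. We first prove a descent theorem for trialitarian groups.

\begin{para}\label{tri}
Let $S$ be simply connected of type ${}^3\!D_4$ and split by $K$. Its Tits class is killed by $2$ and by $3$, so $r(S)$ is defined, and $3r(S)=0$. If $S$ is isotropic then it is quasi-split, since an anisotropic kernel $R_{K/F}SL_1(Q)$ would not be split by $K$. By (R2), $S$ is thus isotropic if and only if $r(S)=0$. In particular, an anisotropic $S$ stays anisotropic over extensions of degree prime to $3$.
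\end{para}

\begin{lem}\label{small}
The Rost invariant has trivial kernel for every simply connected group of type $A_2$ or $G_2$.
\end{lem}

\begin{proof}
For $G_2$ this is the classification of octonion algebras by their norms, and for inner type $A_2$ it is (R3). Let $\eta\in H^1(F,SU(B,\tau))$ have $R(\eta)=0$, and let $Z$ be the centre of $B$. Over an odd degree extension that splits $B$, the class $\eta$ compares two hermitian forms of rank $3$. Their trace forms agree modulo $I^4$, so they are isometric by the Arason--Pfister Hauptsatz. By \cite{BL}, $\eta$ dies in $H^1(F,U(B,\tau))$.

So $\eta$ is given by an element $z\in Z$ of norm $1$, modulo reduced norms of unitary elements. Over $Z$, (R3) gives $z\in\Nrd(B^*)$. Then $z^2=z/\bar z$ is the reduced norm of a unitary element \cite[\S6]{Me}. So is $z^3$, and hence so is $z$.
\end{proof}

Let $V$ be an $8$-dimensional irreducible representation of $S_K$, with invariant quadratic form $Q$. As an $F$-space, $V$ is a representation of $S$. Over $\Fb$ it becomes $\mathbb O^3$, where $\mathbb O$ is the octonion algebra. The three conjugates of $Q$ become the three norms, and there is an invariant cubic $F$-form $N$ which becomes $\operatorname{tr}(xyz)$; see \cite[\S\S35--36]{KMRT}.

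\begin{lem}\label{orbits}
Consider the closed orbits of $\Spin_8$ in $\mathbb O^3$ on which the three norms are all zero or all nonzero. They are distinguished by the three norms and $N$. The nonzero ones have stabilizer $G_2$ or a standard $SL_3$.
\end{lem}

\begin{proof}
The group is transitive on pairs $(x,y)$ with given nonzero norms, with stabilizer $G_2$ acting naturally on $z$. A closed $G_2$-orbit in $\mathbb O$ is determined by norm and trace, and has stabilizer $G_2$ or $SL_3$. This settles the case of nonzero norms, and shows that the principal isotropy group is $SL_3$.

The fixed space of $SL_3$ is $\mathbb D^3$, where $\mathbb D\subset\mathbb O$ is spanned by two orthogonal idempotents. By \cite{Lu}, every closed orbit meets $\mathbb D^3$. The torus $\{t_1t_2t_3=1\}$ centralizing $SL_3$ scales the idempotents in the $i$th factor by $t_i^{\pm1}$. So a nonzero point of $\mathbb D^3$ with zero norms is unstable unless its three entries are nonzero multiples of the same idempotent. Such points are classified by $N$, since the two idempotents are conjugate under $G_2$. The stabilizer of one also fixes the gradient of $N$ there, whose entries are nonzero multiples of the other idempotent. So it fixes $\mathbb D^3$ pointwise, and equals $SL_3$.
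\end{proof}

The equations in the next proof appear in Rost's work on Albert algebras \cite{Ro}. The reduction of degree imitates Springer's proof for quadratic forms.

\begin{prop}\label{euclid}
Let $S$ be as in \ref{tri}. A class $\eta\in H^1(F,S)$ that is trivial over $K$ and over an extension of degree prime to $3$ is trivial.
\end{prop}

\begin{proof}
We have $R(\eta)=0$, so by (R2) we may assume $r(S)\ne0$. Then $S$ and ${}_\eta S$ are anisotropic over all extensions of degree prime to $3$. Let $(V',Q',N')$ be the twist of $(V,Q,N)$ by $\eta$. Suppose that
\begin{equation}\tag{$\dagger$}\label{sys}
Q(v)=Q'(v'),\qquad N(v)=N'(v')
\end{equation}
has a nonzero solution over an extension $E$ of degree prime to $3$. By anisotropy and Kempf's theorem \cite{Ke}, $v$ and $v'$ have closed orbits. As $K\otimes E$ is a field, Lemma \ref{orbits} applies, and the two orbits coincide over $\Fb$. Hence $\eta_E$ comes from the stabilizer of $v$, which has Rost multiplier $1$. By Lemma \ref{small}, $\eta_E$ is trivial.

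Let $L=F(\theta)$ trivialize $\eta$, with $n=[L:F]$ prime to $3$ and as small as possible. Suppose that $n>1$. The minimal polynomial $P(s)$ of $\theta$ stays irreducible over $K$. There is a $KL$-linear isomorphism $\psi\colon V_L\to V'_L$ preserving both forms.

Consider pairs $(f,f')\in V[s]\oplus V'[s]$ of degree at most $n/2$ with $f'(\theta)=\psi f(\theta)$. This condition amounts to $8n$ linear equations over $K$ in $16(\lfloor n/2\rfloor+1)$ unknowns, so there are nonzero solutions. If $n$ is even, the solution space has dimension at least $16$. The map to $V\oplus V'$ given by the coefficient of $s^{n/2}$ is then surjective or has a kernel. As $Q$ is isotropic, we can choose a nonzero solution for which this coefficient is a zero of $Q\perp-Q'$. For either parity, $Q(f)-Q'(f')$ now has degree less than $n$ and vanishes at $\theta$. So it is zero.

Divide $(f,f')$ by the greatest common divisor in $K[s]$ of its coordinates, which is prime to $P$. Let $e\le n/2$ be the resulting degree. The polynomial $N(f)-N'(f')\in F[s]$ has degree at most $3e$ and is divisible by $P$. If its coefficient of $s^{3e}$ vanishes, the leading coefficient of $(f,f')$ solves \eqref{sys} over $F$. Otherwise its quotient by $P$ has degree $3e-n$, which is at most $n/2$ and prime to $3$. Some irreducible factor of the quotient then has degree prime to $3$, and evaluating $(f,f')$ at a root of that factor solves \eqref{sys}. Either way we contradict the minimality of $n$.
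\end{proof}

\begin{para}\label{tetra}
Suppose that the base field has no quadratic extension. Let $A$, $A'$ be commuting standard subgroups of type $A_2$ in a group of type $E_8$, with Tits classes $b$, $b'$. The connected centralizer of $AA'$ is a product of two more groups of type $A_2$. For suitable $3$-dimensional representations $W_1,\dots,W_4$ of the four groups, $W_1\otimes W_2\otimes W_3$ and $W_1\otimes W_2^*\otimes W_4$ each occur once in the Lie algebra. So the two new groups have Tits classes $\pm(b+b')$ and $\pm(b-b')$. Hence \emph{the centralizer of $AA'$ is isotropic if and only if $A\cong A'$.}
\end{para}

\begin{prop}\label{three}
Suppose that $F$ has no quadratic extension. A group $G$ of type $E_8$ that has index one and is split by $K$ is isotropic.
\end{prop}

\begin{proof}
Suppose not, and take $T$ from Proposition \ref{torus}. Two root orbits that are not orthogonal and span different planes generate a subsystem of type $D_4$, and its orthogonal complement also has type $D_4$. The Galois group acts on each without fixed vectors, hence by triality. Let $S$ be the standard subgroup given by the first subsystem. Let $A=SL_1(B)$ be the subgroup $A_\alpha$ for a root $\alpha$ of the second. The connected centralizer $H$ of $A$ has type $E_6$ and contains $S$.

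Let $k$ be the fixed field of a Sylow $3$-subgroup of the absolute Galois group of $F$. Then $G_k$ is split, while $A_k$ and $S_k$ are anisotropic. Over $k$ and its finite extensions, anisotropic tori have even rank, and an anisotropic absolutely almost simple group of rank at most $6$ has type $A_2$, ${}^3\!D_4$, $F_4$ or $E_6$. Also, a connected subgroup of an anisotropic group is reductive.

\emph{Step 1: $H_k$ is isotropic.} (Compare the motivic results on $E_6$ in \cite{GPS}.) Work over $k$, and suppose that $H$ is anisotropic. Let $P\subset G$ be a parabolic subgroup of codimension $57$. The group $(P\cap AH)^\circ$ is anisotropic, reductive, and of dimension at least $86-57=29$. It lies in the derived group $E_7$ of a Levi subgroup of $P$. So it commutes with a nontrivial split torus and has rank at most $6$. If all its simple factors had type $A_2$, its dimension would be at most $24$. So it has a factor of type $D_4$, $F_4$ or $E_6$, which must lie in $H$. Type $E_6$ is impossible, because the connected centralizer $A$ of $H$ is anisotropic. A group of type $F_4$ contains one of type $D_4$. Thus $H$ has a subgroup $D$ of type $D_4$ whose centralizer in $G$ is isotropic.

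By \cite{Dy}, $D$ is standard, so its connected centralizer $D'$ has type $D_4$. Being isotropic over $k$, the group $D'$ is quasi-split. The Tits class of $D$ is trivial, so there is an $\eta\in H^1(k,D)$ with ${}_\eta D$ quasi-split. Then ${}_\eta G\supset{}_\eta D\cdot D'$ has $k$-rank at least $4$. It is split, since there is no anisotropic inner $D_4$ over $k$. So $R(\eta)=0$ and $r(D)=0$. By (R2), $D$ is quasi-split, a contradiction.

\emph{Step 2: $S_k$ has a standard subgroup isomorphic to $A_k$.} By Step 1 and Tits's tables, $H_k$ has a parabolic subgroup $P$ of codimension $21$, whose Levi subgroups have type $A_5$. The anisotropic group $(P\cap S)^\circ$ has dimension at least $7$, so it is not a torus. It lies in a Levi subgroup of $P$, so it has a factor $A'$ of type $A_2$. A subgroup of type $A_2$ in $\Spin_8$ is either standard or isomorphic to $PGL_3$, and $PGL_3$ does not embed in $SL_6$. So $A'$ is standard. It commutes with a nontrivial split torus of $H_k$, and so $A'\cong A_k$ by \ref{tetra}.

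\emph{Step 3: $S$ has a standard subgroup isomorphic to $A$.} By Lemma \ref{move}, we can write $S={}_\eta S_1$, where $S_1$ has a standard subgroup $A_1\cong A$, and where both $S_1$ and $\eta\in H^1(F,S_1)$ are split by $K$. We claim that in any such situation $\eta_k$ comes from the centre $\mu_3$ of $A_1$.

Over $\Fb$, all standard subgroups of type $A_2$ in $S_1$ are conjugate. The normalizer of $A_1$ is an extension of $\Aut(A_1)$ by the centralizer $T_2$, which is a $2$-dimensional torus. By Step 2, $\eta_k$ comes from a class for this normalizer whose image in $H^1(k,\Aut(A_1))$ is trivial. So $\eta_k$ comes from $T_2$. Then $T_2$ embeds in $S_k$, so it is anisotropic, and it is the norm one torus of a cyclic cubic extension of $k$. Therefore $H^1(k,\mu_3)\to H^1(k,T_2)$ is onto, which proves the claim.

In particular $R(\eta)_k\in[B]\cup k^*$. Since $3R(\eta)=0$, corestriction gives $R(\eta)\in[B]\cup F^*$. Twisting $S_1$ by a class in $H^1(F,\mu_3)$ does not change $A_1$, and such a class dies in $H^1(K,A_1)$. After a suitable twist of this kind we may therefore assume $R(\eta)=0$. By the claim and (R3), $\eta_k$ is now trivial. By Proposition \ref{euclid}, $\eta$ is trivial, and so $S\cong S_1$.

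By Step 3 and \ref{tetra}, $G$ is isotropic. This is the desired contradiction.
\end{proof}

\section{Groups of type $E_8$ split by radicals}\label{endsec}

\begin{para}[Proof of the Main Theorem]
First let $F$ have characteristic zero. Having index one is preserved by field extensions. So it suffices to prove the following for every prime $\ell$, over all fields of characteristic zero:
\begin{quote}
$(D_\ell)$ A group $G$ of type $E_8$ that has index one and is split by a cyclic extension of degree $\ell$ is split.
\end{quote}
For $\ell\ge7$ this is Theorem \ref{index}. For $\ell\le5$ we use induction on $\ell$. Let $F'$ be the union of all towers of cyclic extensions of $F$ whose steps have prime degree less than $\ell$. Since $G$ has index one, $r(G)=0$. By Proposition \ref{two}, \ref{three} or \ref{five}, $G_{F'}$ is isotropic, and so it is split by Lemma \ref{iso}. Then $G$ is split by one finite tower. We descend along that tower using $(D_{\ell'})$ for $\ell'<\ell$.

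In prime characteristic, lift the group and its splitting fields as in \ref{lift}. The lifted group has index one and is split by a solvable extension. So it is split, and therefore so is $G$. The last assertion of the theorem follows from \eqref{crit}. \qed
\end{para}

\begin{para}[Proof of Corollary \ref{surf}]
The compositum $F\bar k$ is a union of function fields of dimension at most $2$ over $\bar k$. So it splits $\xi$, by \cite{St} and \cite{dJHS}. It is Galois over $F$ with prosolvable group, and (1) follows from the Main Theorem.

If $k$ is $p$-adic, then $\cd_2F\le4$. So $u$ vanishes, and (2) follows from (1) and \eqref{crit}. If $k$ is finite, lift $\xi$ to a class $\tilde\xi$ over $\tilde F$ as in \ref{lift}. If $R(\xi)=0$, then $R(\tilde\xi)=0$ by Gille's theorem \cite{Gi00}. We have $\cd_2\tilde F\le4$; in residue characteristic $2$ this is \cite{Ka82}. So $u(\tilde\xi)=0$. As $\tilde\xi$ is split by a solvable unramified extension, it is trivial, and so is $\xi$.

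In (3), $R(\xi)$ vanishes over every completion. So it vanishes by Kato's Hasse principle for surfaces over finite fields \cite{Ka86}, and (2) applies. \qed
\end{para}

\begin{para}[Proof of Corollary \ref{equiv}]
The Main Theorem shows that (1) implies (2), and \eqref{crit} shows that (2) implies (3). Assume (3), and let $F'$ be the maximal solvable extension of $F$. It contains all roots of unity and its multiplicative group is divisible. By the norm residue theorem \cite{Vo}, $H^3(F',\Q/\Z(2))$ and $H^5(F',\Z/2)$ are zero. So every $E_8$-torsor over $F$ is trivial over $F'$, and hence over a finite solvable extension of $F$. \qed
\end{para}

\end{document}
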